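\documentclass{article}
\usepackage[text={17.1cm,24.6cm},centering]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm,cite}
\usepackage[breaklinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{notation}[theo]{Notation}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\gr}{\operatorname{gr}}

\title{Dynamical algebras and exact solvability of Schr\"odinger operators\\ on spheres and Euclidean spaces}
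\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13cm}
\begin{center}{\bf Abstract}\end{center}
The Schr\"odinger operators on $S^n$ and $\R^n$, $n\ge2$, whose dynamical algebra is generated, like the rank two Jacobi algebra, by the Hamiltonian and position variables are characterized. The potential is only assumed to be real and smooth on an open set. It is found to be a generalized Calogero--Moser potential obeying the locus conditions, and every such potential qualifies. This is a counterpart in all dimensions of the theorem of Duistermaat and Gr\"unbaum. It is further shown that every maximally superintegrable quantum system with a real rational potential and rational constants of motion, of any order, has such a dynamical algebra. When the system is confining, the exact solvability conjectured by Tempesta, Turbiner and Winternitz follows.
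\end{minipage}
\end{center}

\medskip
\section{Introduction}

Two algebras enter the algebraic solution of a quantum model. The symmetry algebra acts within each energy level, and it is as large as possible for the maximally superintegrable systems \cite{MPW}. The dynamical algebra connects different levels. For the generic superintegrable model
\begin{equation}\label{generic}
H=-\Delta_{S^2}+\frac{a^2-\frac14}{x_1^2}+\frac{b^2-\frac14}{x_2^2}+\frac{c^2-\frac14}{x_3^2},
\end{equation}
Cramp\'e, Labriet, Morey, Tsujimoto, Vinet and Zhedanov \cite{source} have shown that the dynamical algebra is the rank two Jacobi algebra $\fJ_2$. It is generated by $H$ and the functions $x_i^2$. Multiplication by one of these functions changes the level by at most one unit, and the resulting recurrence relations determine the wavefunctions.

This raises two questions. Which Hamiltonians have a dynamical algebra of this kind? Does superintegrability force one to exist?

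On the line, the first question is essentially the bispectral problem, which Duistermaat and Gr\"unbaum \cite{DG} solved in the case of a continuous spectral parameter. In higher dimensions, large families of examples are known \cite{CV,CFV,BC}, but we know of no characterization. The second question is tied to the conjecture of Tempesta, Turbiner and Winternitz \cite{TTW} that maximally superintegrable systems in Euclidean space are exactly solvable. That conjecture has been checked model by model; see \cite{TLW} for a recent account. We shall answer the first question for all real potentials and the second for real rational ones.

\subsection{Dynamical algebras of Jacobi type}

Let $M$ be $\R^n$ or the unit sphere $S^n\subset\R^{n+1}$, with $n\ge2$, and let
\begin{equation}
H=-\Delta_M+V,
\end{equation}
where $V$ is real and smooth on a connected open set $\Omega\subset M$. On the sphere we also use the shifted Hamiltonian $\Lambda=H-E_0+\frac14(n-1)^2$, where $E_0$ is a real constant, and the polynomials $F_k$ defined by
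\begin{equation}\label{Fk}
F_k(a^2,b^2)=\prod_{l=0}^{k}\big(a^2-(b+k-2l)^2\big).
\end{equation}

\begin{defi}\label{def:jacobi}
A smooth function $f$ on $\Omega$, viewed as a multiplication operator, obeys a \emph{closure relation} if
\begin{align}
\Phi(\ad H)f&=0\quad\text{for some polynomial }\Phi\ne0 &&(M=\R^n),\label{closE}\\
F_k(\Lambda_{\rm l},\Lambda_{\rm r})f&=0\quad\text{for some integer }k\ge0 &&(M=S^n).\label{closS}
\end{align}
Here $\Lambda_{\rm l}$ and $\Lambda_{\rm r}$ denote left and right multiplication by $\Lambda$. We say that $H$ has a \emph{dynamical algebra of Jacobi type} if $n$ functionally independent functions obey closure relations (for a common value of $E_0$ on the sphere).
\end{defi}

The term closure relation is taken from \cite{Odake}. These relations are the operator form of recurrence relations of bounded length. In \eqref{closE}, $f$ changes the energy by one of finitely many amounts. In \eqref{closS}, it changes $\sqrt\Lambda$ by one of $-k,-k+2,\dots,k$. For the model \eqref{generic}, the functions $x_i^2$ obey \eqref{closS} with $k=2$.

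When $V$ is rational, we call $H$ \emph{maximally superintegrable} if it commutes with $2n-1$ differential operators with rational coefficients whose ordered monomials are linearly independent. Their orders are arbitrary, and no separation of variables is assumed.

\subsection{Locus potentials and the main results}

Let $X$ be the complexification of $M$, that is, $\C^n$ or the quadric $x\cdot x=1$ in $\C^{n+1}$. A \emph{wall} is the zero set in $X$ of a complex affine function $\alpha$ with $\nabla\alpha\cdot\nabla\alpha=1$; on the sphere $\alpha$ is required to be linear. The reflection in the wall is $s_\alpha(x)=x-2\alpha(x)\nabla\alpha$.

\begin{defi}\label{def:locus}
A \emph{locus potential} is a function
\begin{equation}\label{locus}
V=P+\sum_{\alpha}\frac{m_\alpha(m_\alpha+1)}{\alpha(x)^2},
\end{equation}
with the following properties. The sum is over finitely many distinct walls and has non-zero coefficients. The polynomial $P$ has degree at most two, and is constant on the sphere. For each wall, either
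\begin{enumerate}
\item[(i)] $V\circ s_\alpha=V$, in which case the wall is called a \emph{mirror}, or
\item[(ii)] $m_\alpha$ is a positive integer and $V-V\circ s_\alpha$ vanishes to order at least $2m_\alpha+1$ on the wall.
\end{enumerate}
It is \emph{resonant} if the Hessian of $P$ is zero, or has non-zero eigenvalues $2\omega_i^2$ with all ratios $\omega_i/\omega_j$ rational.
\end{defi}

Condition (ii) is due to Chalykh, Feigin and Veselov \cite{CFV}, and its combination with (i) to Berest and Chalykh \cite{BC}. The class contains the Calogero--Moser potentials of finite reflection groups. It also contains purely quantum potentials, such as the rational extensions of the oscillator \cite{Obl} and
\begin{equation}\label{example}
V=\omega^2(x_1^2+x_2^2)+\frac{m(m+1)}{x_1^2}+\sum_\pm\frac{4(m+1)}{(x_1\pm\sqrt{2m+1}\,x_2)^2}.
\end{equation}

\begin{theo}\label{th:A}
Let $V$ be real and smooth on $\Omega$. Then $H$ has a dynamical algebra of Jacobi type if and only if $V$ is a locus potential.
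\end{theo}

This applies in particular to the bispectral problem in $\R^n$. Suppose that $H\psi=E(k)\psi$ and $B_i(k,\partial_k)\psi=f_i(x)\psi$ for $n$ independent functions $f_i$, and that no non-zero differential operator in $x$ annihilates $\psi(x,k)$ for all $k$. Then $(\ad H)^Nf_i=0$ for large $N$, as in \cite{DG}. Hence $V$ is a locus potential.

\begin{theo}\label{th:B}
Let $V$ be real and rational. If $H$ is maximally superintegrable, then it has a dynamical algebra of Jacobi type. More precisely, $H$ is maximally superintegrable if and only if $V$ is a resonant locus potential.
\end{theo}

\begin{theo}\label{th:C}
Let $V$ be a real locus potential. If $M=\R^n$, assume that the Hessian of $P$ is positive definite. There are an explicit function $\psi_0$ and an infinite dimensional space of polynomials $\cP$ such that $\psi_0\cP$ is a module of the dynamical algebra. It is the union of a flag of finite dimensional spaces preserved by $H$. Up to an additive constant, the eigenvalues have the form
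\begin{equation}
2(k_1\omega_1+\dots+k_n\omega_n)\quad(M=\R^n),\qquad (\mu+k)(\mu+k+n-1)\quad(M=S^n),
\end{equation}
with non-negative integers $k_i,k$ and an explicit constant $\mu$.

If every wall that meets $M$ is a mirror with $m_\alpha\ge-\frac12$, the module is irreducible and its eigenfunctions provide an orthogonal basis of $L^2$ of a chamber.
\end{theo}

Theorems \ref{th:B} and \ref{th:C} establish the conjecture of \cite{TTW} for confining rational systems. Exact solvability is meant here in the algebraic sense of an invariant flag of polynomial spaces with explicit eigenvalues.

The main novelty is the necessity part of Theorems \ref{th:A} and \ref{th:B}. The closest earlier results assume more. In \cite{CFV,BV}, the poles are shown to lie on hyperplanes when a Baker--Akhiezer function or an intertwiner with the Laplacian is given. In \cite{Tan,BC}, the locus conditions are derived for potentials that are already of inverse square form and have integrals with constant principal symbols. The converse direction is largely known \cite{CV,CFV,CO,BC}, as is the superintegrability of the Calogero--Moser models and of their angular parts \cite{Woj,FLP}. We include proofs that cover all the cases needed.

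\subsection{Outline}

Section \ref{sec:res} shows that under either hypothesis the potential is rational and has no residues along complex geodesics. Scaling limits are used in Section \ref{sec:poles} to obtain the form \eqref{locus}, and the conditions (i) and (ii) are derived in Section \ref{sec:locus}. The dynamical algebra of a locus potential is constructed in Section \ref{sec:dyn}. It is used in Section \ref{sec:sol} to solve the model, to produce the constants of motion and to describe the non-singular potentials. Concluding remarks follow. Appendix \ref{app:A} proves that two families of limiting Hamiltonians are not superintegrable, and Appendix \ref{app:B} contains the facts needed on pseudo-differential operators.

\section{Rationality and residues}\label{sec:res}

At high energy the potential is a small perturbation of the free motion. We shall extract the consequences of the first order of this perturbation.

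\begin{notation}
Symbols are taken with $p=-i\partial$, and $p^2$ denotes the symbol of $-\Delta_M$. The commutator $i[A,B]$ corresponds to $\{a,b\}=\nabla_pa\cdot\nabla_xb-\nabla_xa\cdot\nabla_pb$. We write $D=i\ad H$ and $\partial_t=\{p^2,\cdot\}$. An operator is \emph{$D$-finite} if a non-zero polynomial in $D$ annihilates it. The $D$-finite operators form an algebra.
\end{notation}

\subsection{From the sphere to Euclidean space}\label{sec:cone}

Let $M=S^n$, let $r=|x|$ and $\vartheta=r\partial_r+\frac{n-1}2$. On the cone over $\Omega$ consider
\begin{equation}\label{cone}
\widehat H=-\Delta_{\R^{n+1}}+\frac{V-E_0}{r^2}=r^{-2}(\Lambda-\vartheta^2).
\end{equation}
The operators $r^2$, $\vartheta+1$ and $\widehat H$ span $\mathfrak{sl}_2$.

\begin{lemm}\label{lem:cone}
For every function $f$ on $\Omega$, one has $(\ad\widehat H)^{k+1}(r^kf)=r^{-k-2}F_k(\Lambda_{\rm l},\Lambda_{\rm r})f$.
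\end{lemm}

\begin{proof}
As $\Lambda$ commutes with $r$ and $\vartheta$, we may replace $\Lambda_{\rm l},\Lambda_{\rm r}$ by numbers $a^2,b^2$. Put $h_a=r^{-2}(a^2-\vartheta^2)$. The maps $T\mapsto[r^2,T]$, $T\mapsto[\vartheta,T]$ and $T\mapsto h_aT-Th_b$ represent $\mathfrak{sl}_2$, and $r^k$ is a highest weight vector of weight $k$. Its image under the $(k+1)$-th power of the third map therefore commutes with $r^2$, so it is a constant multiple of $r^{-k-2}$. Applying it to the power of $r$ on which $\vartheta=b$, which $h_b$ annihilates, gives the constant \eqref{Fk}.
\end{proof}

If $H$ has a dynamical algebra of Jacobi type, then so does $\widehat H$, with the functions $r^2$ and $r^{k_i}f_i$. A Euclidean locus potential that is homogeneous of degree $-2$ has $P=0$ and linear walls, and it restricts to a locus potential on the sphere. For the necessity parts of Theorems \ref{th:A} and \ref{th:B}, it is thus enough to treat the following two hypotheses:
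\begin{enumerate}
\item[(J)] $M=\R^n$, and independent functions $f_1,\dots,f_n$ obey closure relations;
\item[(S)] $M=\R^n$ or $S^n$, $V$ is rational, and $H$ is maximally superintegrable.
\end{enumerate}
One of them is assumed until the end of Section \ref{sec:locus}.

\subsection{Vanishing of the residues}

\begin{prop}\label{prop:res}
The potential $V$ is rational, and along a generic complex geodesic of $X$ the form $V\,dt$ has no residues. Under {\rm(J)}, the $f_i$ are polynomials.
\end{prop}

\begin{proof}
Assume (J), and let $f$ be one of the $f_i$, with a closure polynomial of degree $N$. The symbol of order $k$ of $D^kf$ is $\partial_t^kf$. Hence $\partial_t^Nf=0$, and $f$ is a polynomial.

Write $D^kf=(-i\ad\Delta)^kf+g_k$. The operator $g_k$ has order at most $k-2$, and its symbol $\gamma_k$ of that order satisfies
\begin{equation}\label{gam}
\gamma_0=0,\qquad\gamma_{k+1}=\partial_t\gamma_k+\{V,\partial_t^kf\}.
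\end{equation}
The closure relation shows that $\gamma_N$ is a polynomial in $(x,p)$. For $x$ in a ball contained in $\Omega$ and $p\ne0$, choose a smooth function $S(x,p)$ with $\partial_tS=V$. Then \eqref{gam} is solved by $\gamma_k=\partial_t^k\{S,f\}-\{S,\partial_t^kf\}$. With $Y=\nabla_pS$ we obtain
\begin{equation}
\partial_t^N(Y\cdot\nabla f)=\gamma_N,\qquad\partial_t^2Y=-2\nabla V.
\end{equation}
Let $J$ be the Jacobian determinant of $f_1,\dots,f_n$. By the first equation, $JY$ is a polynomial in $t$ of bounded degree on every chord of the ball. By the second, the same holds for $J^3\nabla V$, which is therefore a polynomial in $x$.

On each generic chord we also have $V=\text{const}-\partial_t(p\cdot Y)$. Thus $V$ is rational in $t$ and has a rational primitive. In particular the closed rational form $dV$ has no logarithmic part, and $V$ is rational. Having a rational primitive is an algebraic condition on a generic line, and the real lines meeting the ball are Zariski dense. This proves the claim under (J).

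Assume (S). We may suppose that the $2n-1$ constants of motion have algebraically independent principal symbols; this is Lemma \ref{lem:count} below with zero weights. Let $I$ be one of them, of order $k$. Its principal symbol $K$ is a Killing tensor. On a space of constant curvature, every Killing tensor is a polynomial in Killing vectors \cite{Tho}, and so is the symbol of an operator commuting with $\Delta_M$. Since $[\Delta_M,I]=[V,I]$ has order at most $k-1$, subtracting two such operators from $I$ leaves an operator of order at most $k-2$. Its symbol $B$ of that order is rational and satisfies
\begin{equation}\label{born}
\partial_tB+\{V,K\}=0.
\end{equation}
Let $\varrho(x,p)$ be the residue of $V\,dt$ at a generic transversal intersection of the geodesic through $(x,p)$ with the polar divisor. Integrating \eqref{born} around a small loop in $t$ gives $\{\varrho,K\}=0$. This holds for $2n-1$ independent functions $K$, so $\varrho$ is a function of $p^2$. By homogeneity, $\varrho=c/\sqrt{p^2}$. But $\varrho$ is rational in $p$ when $x$ is on the divisor, and $n\ge2$. Hence $c=0$.
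\end{proof}

\begin{prop}\label{prop:flat}
Every irreducible component $\Sigma$ of the polar divisor of $V$ lies in a hyperplane $\ell=0$, with $\ell$ linear on the sphere. The order $j$ of the pole is at least $2$, and $\ell^jV|_\Sigma$ is a non-zero polynomial of degree at most $j-2$. If $j=2$, then $V-c/\ell^2$ is regular along $\Sigma$ for some constant $c$.
\end{prop}

\begin{proof}
On the sphere, replace $V$ by its local extension $V(x/r)/r^2$. A line $x+\tau v$ projects onto a geodesic whose arc length element is a constant multiple of $d\tau/r^2$. In both cases we thus have a meromorphic function on flat space without residues along lines.

Near a generic point of the pole write it as $g/s^j$, with $g\ne0$ and $ds\ne0$. On the line through this point with direction $v$, let $s=a\tau+b\tau^2+\cdots$. The residue, multiplied by $a^{2j-1}$, is a polynomial in $v$. On the hyperplane $a=0$ it equals $\binom{-j}{j-1}g\,b^{j-1}$. Hence $j\ge2$, and $b$ vanishes on tangent vectors. The pole is therefore a hyperplane, and we may take $s=\ell$.

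The residue is now $\partial_v^{j-1}g/((j-1)!\,a^j)$. All derivatives of $g$ of order $j-1$ thus vanish on the hyperplane, which gives the remaining statements.
\end{proof}

\section{The form of the potential}\label{sec:poles}

It remains to exclude poles of order greater than two, poles on isotropic hyperplanes and fast growth at infinity. Each of these would give a scaling limit of $H$ with too few constants of motion.

\subsection{Scaling limits}

Choose birational coordinates $x_1,\dots,x_n$ on $X$, and real weights such that
\begin{equation}
\wt x_i+\wt\partial_i=-\gamma\qquad\text{for all }i,\text{ with }\gamma\ge0.
\end{equation}
The weight of a polynomial is the least weight of its monomials, and its initial form is the sum of the terms of that weight. These notions extend to rational functions and to differential operators with rational coefficients. If $\gamma=0$, initial forms multiply as operators. If $\gamma>0$, they commute and are viewed as functions of $(x,p)$; the commutator then induces the Poisson bracket. The initial form $H_0$ of $H$ is accordingly a quantum or a classical Hamiltonian. In both cases, the principal symbol of an initial form means its part of highest degree in $p$.

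Let $\cE\ni1$ be a finite dimensional space of operators with rational coefficients. Denote by $\cE^N$ the span of the products of $N$ of its elements, and by $\gr\cE^N$ the span of the initial forms of the elements of $\cE^N$. The two spaces have the same dimension. The following is a version of Ziglin's lemma \cite{Zig}.

\begin{lemm}\label{lem:count}
Let $c>0$. Suppose that for infinitely many $N$, the constants of motion of $H_0$ in $\gr\cE^N$ form a space of dimension at least $cN^{2n-1}$. Then $2n-1$ of them are initial forms with algebraically independent principal symbols.
\end{lemm}

\begin{proof}
To an initial form attach the lexicographically leading exponent in $\Z^{2n}$ of its principal symbol; the exponent of a quotient is the difference of the exponents. A graded space has as many distinct leading exponents as its dimension. The elements of $\cE^N$ have order $O(N)$, and their coefficients have numerators and denominators of degree $O(N)$. The exponents therefore lie in a ball of radius $O(N)$. A linear subspace of dimension $2n-2$ contains only $O(N^{2n-2})$ lattice points of that ball. So for some $N$ there are $2n-1$ linearly independent exponents, and the corresponding symbols are algebraically independent.
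\end{proof}

Under (S), let $\cE$ be spanned by $1$ and the given constants of motion. Under (J), let it be spanned by $1$ and all the $D^kf_i$. In both cases the elements of $\cE^N$ are $D$-finite.

\begin{prop}\label{prop:limit}
Assume {\rm(S)}, or assume {\rm(J)} and $\wt H+\gamma<0$. For some $N$, there are $2n-1$ elements of $\cE^N$ whose initial forms are constants of motion of $H_0$ with algebraically independent principal symbols.
\end{prop}

\begin{proof}
Under (S), the whole of $\gr\cE^N$ consists of constants of motion, and Lemma \ref{lem:count} applies. Under (J), the symbols of the $f_i$ and $Df_i$ are independent, so $\dim\cE^N\ge cN^{2n}$. The space $\cE^N$ is stable under $D$. Hence the bracket with $H_0$ acts on $\gr\cE^N$, and it shifts weights by $\wt H+\gamma<0$. The weights that occur lie in an interval of length $O(N)$. The action is therefore nilpotent of index $O(N)$, and its kernel has dimension at least $c'N^{2n-1}$.
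\end{proof}

Near a point $x_0\in X$ we use Cartesian or stereographic coordinates centred at $x_0$. In these coordinates
\begin{equation}\label{stereo}
\Delta_M=\rho^2\Delta-\tfrac{\epsilon(n-2)}2\rho\;x\cdot\nabla,\qquad\rho=1+\tfrac\epsilon4\,x\cdot x,
\end{equation}
with $\epsilon=0$ for $\R^n$ and $\epsilon=1$ for $S^n$. The equation of a hyperplane through $x_0$ becomes a linear form divided by $\rho$. Suppose that the lowest homogeneous component $U$ of $V$ at $x_0$ has degree $-e\le-2$. The weights
\begin{equation}\label{zoom}
\wt x_i=1,\qquad\wt\partial_i=-e/2
\end{equation}
then give $H_0=-\Delta+U$ if $e=2$, and $H_0=p^2+U$ if $e>2$. Proposition \ref{prop:limit} applies, since $\wt H+\gamma=-1-e/2$.

\subsection{The poles}

\begin{prop}\label{prop:walls}
One has $V=P+\sum_\alpha c_\alpha/\alpha^2$, where the sum is over finitely many walls and $P$ is a polynomial.
\end{prop}

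\begin{proof}
Let $\Sigma$, $\ell$ and $j$ be as in Proposition \ref{prop:flat}. Suppose first that $\nabla\ell\cdot\nabla\ell\ne0$, so that $\Sigma$ is a wall. If $j\ge3$, the limit at a generic point of $\Sigma$ is $p^2+c\,x_1^{-j}$ with $c\ne0$. This contradicts Lemma \ref{lem:hom}. Hence $j=2$, and the polar part is $c_\alpha/\alpha^2$.

Suppose now that $\nabla\ell$ is isotropic. After a real isometry, we may take $\ell=z=x_1+ix_2$. Put $\bar z=x_1-ix_2$, and let $x_0\in\Sigma$ be a generic real point of $\{z=\bar z=0\}$. The lowest component $U$ of $V$ at $x_0$ is real and depends only on $z$ and $\bar z$. Let $-e$ be its degree.

By Proposition \ref{prop:flat}, near $x_0$ we have $V=F/(z^jG)$. Here $F$ is holomorphic, and $G$ is a product of $q\ge0$ linear forms in $z,\bar z$, none proportional to $z$. The degree bound in the same proposition shows that $F|_{z=0}$ vanishes to order at most $q+j-2$ on $\bar z=0$. Therefore $e\ge2$, and if $e=2$ then $U$ has a pole of order $j\ge2$ on $z=0$.

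The case $e=2$ is excluded by Lemma \ref{lem:null}. If $e\ge3$, the terms $c_\alpha/\alpha^2$ do not contribute to $U$, whose poles are then confined to $z\bar z=0$. At a maximum of $|U|$ on the real unit circle, $U\ne0$ and $\nabla U$ is radial. This contradicts Lemma \ref{lem:hom}.

All poles are thus walls, and $V-\sum c_\alpha/\alpha^2$ is regular on $X$.
\end{proof}

\subsection{The behaviour at infinity}

\begin{prop}\label{prop:infty}
On $\R^n$ one has $\deg P\le2$, and under {\rm(S)} the resonance condition holds. On $S^n$ the function $P$ is constant.
\end{prop}

\begin{proof}
Let $M=\R^n$, and let $P_d$ be the top homogeneous part of the real polynomial $P$, with $d\ge2$. The weights $\wt x_i=-1$ and $\wt\partial_i=-d/2$ give $H_0=p^2+P_d$ and $\wt H+\gamma=1-d/2$. If $d\ge3$, Proposition \ref{prop:limit} contradicts Lemma \ref{lem:hom}, applied at a maximum of $|P_d|$ on the unit sphere.

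If $d=2$ and (S) holds, the generic trajectories of $H_0$ lie on level curves of $2n-1$ independent rational functions, so they are algebraic. Take $\omega_1\ne0$. The function $e^{2i\omega_1t}$ is algebraically independent of $t$, and also of $e^{2i\omega_jt}$ when $\omega_j/\omega_1$ is not rational. This gives the resonance condition.

Let $M=S^n$, so that (S) holds, and suppose that $P$ is not constant. Represent it by a polynomial of least degree $d$; its top part $P_d$ is not divisible by $x\cdot x$. Choose null vectors $e_\pm$ with $e_+\cdot e_-=\frac12$, $P_d(e_+)\ne0$ and all $\alpha(e_+)\ne0$. After rescaling them, $P_d(e_+)=-1$. Parametrize $X$ by
\begin{equation}
x=u\,e_++u\,y+(u^{-1}-u\,y\cdot y)\,e_-,\qquad y\perp e_\pm.
\end{equation}
The metric becomes $-du^2/u^2+u^2dy\cdot dy$. The weights $\wt u=-1$ and $\wt y_i=1$, with $\gamma=d/2$, give
\begin{equation}
-H_0=u^2p_u^2-u^{-2}p_y\cdot p_y+u^d.
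\end{equation}
Take $u>0$, $p_u$ real, and $y,p_y$ imaginary. Such initial data are Zariski dense. Generically $u(t)$ is periodic and non-constant, while $\dot y=2u^{-2}p_y$ has non-zero mean. The trajectory is then not algebraic, contrary to Proposition \ref{prop:limit}.
\end{proof}

\section{The locus conditions}\label{sec:locus}

We now examine $H$ near one wall. The even part of the potential can be removed by a formal conjugation. Removing the first odd term requires a logarithm, unless the coupling takes special values.

\begin{prop}\label{prop:locus}
Suppose that $V-V\circ s_\alpha$ is non-zero and vanishes to order exactly $j$ on the wall $\alpha$. Then $c_\alpha=m(m+1)$ for a positive integer $m$ with $2m+1\le j$.
\end{prop}

\begin{proof}
The order $j$ is odd and positive. Choose a generic point of the wall, away from the other poles of $H$ and of the elements of $\cE$. Use the coordinates \eqref{stereo}, written $(x,y)$ with the wall at $x=0$, and the weights \eqref{zoom} with $e=2$. Then
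\begin{equation}
H_0=h-\Delta_y,\qquad h=-\partial_x^2+c_\alpha/x^2.
\end{equation}
We work with series of increasing weight in the algebra $\Psi$ of Appendix \ref{app:B}, which has a subalgebra $\cB$ and a derivation $\tau=\partial/\partial\log x$.

By \eqref{stereo}, $H$ is the sum of $\rho^2H_0$, a multiple of $\rho\,(x\partial_x+y\cdot\nabla_y)$, and a holomorphic function. Hence
\begin{equation}
H=H_0+B+g\,x^j+\cdots,\qquad g\in\C\setminus\{0\},
\end{equation}
where $B\in\cB$ has only weights greater than $-2$, and dots stand for terms of weight greater than $j$. If $S$ is homogeneous of positive weight, the conjugation $(1+S)^{-1}H(1+S)$ adds $[H_0,S]$ and terms of higher weight. By Lemma \ref{lem:psi}(a), finitely many such conjugations with $S\in\cB$ remove $B$. They leave the term $g\,x^j$ unchanged and involve no logarithm. A last conjugation by $1-gS_j$, with $S_j$ from Lemma \ref{lem:psi}(c), gives $\widetilde H=H_0+\cdots$.

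Let $A\in\cE^N$ have weight $w_0$ and initial form $A_0$. Let $\widetilde A=\sum_{w\ge w_0}\widetilde A_w$ be its image under the same conjugations. Only the last one introduces a logarithm, so
\begin{equation}\label{logA}
\tau\widetilde A_{w_0+j+2}=-g\,[A_0,\tau S_j].
\end{equation}
Since $A$ is $D$-finite, $\sum_{l=0}^qa_l(\ad\widetilde H)^{q-l}\widetilde A=0$ for some constants with $a_0=1$. For $w\le w_0+j+2$, the component of weight $w-2q$ of this relation reads
\begin{equation}
\sum_{l=0}^qa_l(\ad H_0)^{q-l}\widetilde A_{w-2l}=0.
\end{equation}
By induction on $w$, a power of $\ad H_0$ annihilates $\widetilde A_w$ for all these $w$. Lemma \ref{lem:psi}(b) and \eqref{logA} now give $[A_0,\tau S_j]=0$.

Suppose that the conclusion fails. As $c_\alpha\ne0$, Lemma \ref{lem:psi}(c) shows that $(\tau S_j)^2$ is a non-zero multiple of $h^{-j-2}$. Then $A_0$ commutes with $h^{j+2}$, and its principal symbol Poisson commutes with $p_x$. Proposition \ref{prop:limit} would thus give $2n-1$ independent functions commuting with both $p^2$ and $p_x$. This is impossible for $n\ge2$.
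\end{proof}

Propositions \ref{prop:walls}, \ref{prop:infty} and \ref{prop:locus}, together with Subsection \ref{sec:cone}, prove the necessity parts of Theorems \ref{th:A} and \ref{th:B}.

\section{The dynamical algebra of a locus potential}\label{sec:dyn}

From now on $V$ is a real locus potential. We follow the method of quasi-invariants of \cite{CV,CFV,BC}. The constructions are made in Euclidean space. For the sphere, they are applied to the operator \eqref{cone} with $E_0=P$ and then restricted to $r=1$.

\subsection{The generators}

The reflections in the mirrors form a finite set of involutions that is closed under conjugation by its own elements. By Dietzmann's lemma they generate a finite group $W$. All mirrors are real. Indeed, if $\alpha$ is a mirror then so is $\bar\alpha$, and $\nabla\alpha\cdot\nabla\bar\alpha\ge1$, so that $s_\alpha s_{\bar\alpha}$ has finite order only if $\alpha=\bar\alpha$.

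We choose the $m_\alpha$ constant on $W$-orbits and put
\begin{equation}
\delta=\prod_{\alpha\text{ not a mirror}}\alpha^{m_\alpha}.
\end{equation}
The reflection in a mirror multiplies $\delta$ by a sign. This sign is $+1$, because $\delta$ does not vanish identically on the mirror.

Let $\cR$ be the algebra of $W$-invariant polynomials $f$ such that $f-f\circ s_\alpha$ vanishes to order at least $2m_\alpha+1$ on every wall that is not a mirror. It contains $\delta^2\C[x]^W$, and hence a full set of independent functions. We define $\fJ(V)$ as the algebra generated by $H$ and $\cR$. For the model \eqref{generic}, $\cR$ is generated by the $x_i^2$, and $\fJ(V)$ is the realization of $\fJ_2$ found in \cite{source}.

\subsection{The closure relations}

Near a generic point of a wall, take Cartesian coordinates $(x,y)$ with $x=\alpha$. Let $\cO$ be the ring of holomorphic germs and $\cO^+$ the subring of germs even in $x$. Put
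\begin{equation}
\cM_\alpha=x^{m_\alpha+1}\cO^+\quad\text{for a mirror},\qquad
\cM_\alpha=x^{-m_\alpha}\cO^++x^{m_\alpha+1}\cO^+\quad\text{otherwise}.
\end{equation}
In the second case $x^{m_\alpha}\cO\subset\cM_\alpha\subset x^{-m_\alpha}\cO$. The even parts of $H$ and of the elements of $\cR$ preserve each summand. Their odd parts vanish in the first case and lie in $x^{2m_\alpha+1}\cO$ in the second. Hence $\fJ(V)$ preserves $\cM_\alpha$.

\begin{lemm}\label{lem:symb}
The principal symbol $\sigma(A)$ of every $A\in\fJ(V)$ is a polynomial in $(x,p)$.
\end{lemm}

\begin{proof}
It suffices to prove regularity at a generic point of each wall. If the wall is not a mirror, then $x^{m_\alpha}A^kx^{m_\alpha}$ preserves $\cO$ and so has holomorphic coefficients. Thus $x^{2m_\alpha}\sigma(A)^k$ is regular for all $k$, and $\sigma(A)$ is regular.

At a mirror, let $h=-\partial_x^2+m_\alpha(m_\alpha+1)/x^2$. Consider the monomials $(x\partial_x)^\varepsilon h^a\partial_y^\beta$ with $\varepsilon\in\{0,1\}$. Their linear combinations with coefficients in $\cO^+$ form an algebra, which contains $\fJ(V)$. The principal symbols of these monomials are regular and linearly independent over $\cO^+$. Hence $\sigma(A)$ is regular.
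\end{proof}

\begin{prop}\label{prop:closure}
On $\R^n$, every element of $\fJ(V)$ is $D$-finite. On $S^n$, every homogeneous $f\in\cR$ of degree $k$ obeys \eqref{closS}.
\end{prop}

\begin{proof}
Give $x_i$ and $\partial_i$ degree one. By Lemma \ref{lem:symb}, the elements of $\fJ(V)$ of degree at most $N$ form a finite dimensional space. This space is stable under $D$, because $H$ has degree two and a commutator lowers the sum of the degrees by two.

For the sphere, $\ad\widehat H$ is locally finite and lowers the degree of homogeneity, so it is locally nilpotent. Thus $f$ is a highest weight vector of weight $k$ in a finite dimensional $\mathfrak{sl}_2$-module, and $(\ad\widehat H)^{k+1}f=0$. Lemma \ref{lem:cone} gives \eqref{closS}.
\end{proof}

This completes the proof of Theorem \ref{th:A}.

\section{Algebraic solution of the models}\label{sec:sol}

We first construct the module of $\fJ(V)$ that carries the wavefunctions. It is then used to find the constants of motion.

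\subsection{The wavefunctions}

On $\R^n$, take $P=\sum\omega_i^2x_i^2$, after an isometry and a shift of the energy. We assume that the $\omega_i$ are non-zero and that their ratios are positive. On the sphere take $P=0$ and $\omega_i=0$. Put
\begin{equation}
\psi_0=e^{-\frac12\sum\omega_ix_i^2}\prod_\alpha\alpha^{\mu_\alpha},\qquad
\mu_\alpha=\begin{cases}m_\alpha+1&\text{for a mirror},\\-m_\alpha&\text{otherwise},\end{cases}\qquad\mu=\sum_\alpha\mu_\alpha.
\end{equation}
Let $\cP$ be the space of $W$-invariant polynomials $q$ such that $\psi_0q\in\cM_\alpha$ at the generic points of every wall. The condition holds automatically at the mirrors, and $\cP\supset\delta^2\C[x]^W$. In particular, no non-zero differential operator annihilates $\psi_0\cP$.

\begin{prop}\label{prop:flag}
The space $\psi_0\cP$ is a module of $\fJ(V)$. It is the union of a flag of finite dimensional $H$-invariant spaces, with the eigenvalues stated in Theorem \ref{th:C}. On $\R^n$, $H$ is diagonalizable on it.
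\end{prop}

\begin{proof}
For $q\in\cP$, the function $\psi_0^{-1}H\psi_0q$ is rational and $W$-invariant. Since $H$ preserves each $\cM_\alpha$, it has no poles and belongs to $\cP$. Likewise $\cR\cP\subset\cP$.

On $\R^n$, give $x_i$ the degree $|\omega_i|$. A direct computation gives
\begin{equation}
\psi_0^{-1}H\psi_0=2\sum_i\omega_ix_i\partial_i+\text{const}+(\text{terms that lower the degree}).
\end{equation}
The flag is given by the degree. The operator $H$ acts on its successive quotients by distinct scalars, and is therefore diagonalizable.

For the sphere, $\cP$ is graded. If $q$ is homogeneous of degree $k$, then \eqref{cone} gives on $r=1$
\begin{equation}
H\psi_0q=(\mu+k)(\mu+k+n-1)\,\psi_0q+\widehat H\psi_0q.
\end{equation}
The last term is $\psi_0$ times an element of $\cP$ of degree $k-2$.
\end{proof}

\begin{prop}\label{prop:hilbert}
Let $\omega_i>0$ if $M=\R^n$. Suppose that every wall meeting $M$ is a mirror with $m_\alpha\ge-\frac12$, and let $C\subset M$ be a chamber of $W$. Then $\psi_0\cP$ is spanned by an orthogonal basis of $L^2(C)$ consisting of eigenfunctions of $H$, and it is irreducible under $\fJ(V)$.
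\end{prop}

\begin{proof}
On $M$, $|\delta|$ is bounded away from zero, so $\psi_0\cP\subset L^2(C)$. The boundary terms in Green's formula carry the factor $|\psi_0|^2$ and vanish. Thus $H$ is symmetric on $\psi_0\cP$, and the flag yields an orthogonal eigenbasis with finite dimensional eigenspaces. The $W$-invariant measure $|\psi_0\delta^2|^2dx$ has exponential moments, so polynomials are dense in its $L^2$ space. Hence $\psi_0\delta^2\C[x]^W$ is dense in $L^2(C)$.

The algebra $\fJ(V)$ is closed under adjoints. A submodule is the sum of its intersections with the eigenspaces, so its orthogonal complement in $\psi_0\cP$ is a complementary submodule. Suppose that both contain non-zero elements, $\psi_0q$ and $\psi_0q'$. As $\delta^2q$ and $\delta^2q'$ lie in $\cR$, both submodules then contain $\psi_0\delta^2qq'$, which is a contradiction.
\end{proof}

Theorem \ref{th:C} is now proved.

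\begin{rema}
If a real wall is not a mirror, as in \eqref{example} for generic $m$, the functions in $\psi_0\cP$ may have poles on it. Proposition \ref{prop:flag} still holds, but we make no claim in that case about the spectrum of a self-adjoint realization of $H$.
\end{rema}

\subsection{The constants of motion}

\begin{prop}\label{prop:super}
If $V$ is resonant, then $\fJ(V)$ contains $2n-1$ constants of motion with algebraically independent principal symbols.
\end{prop}

\begin{proof}
Let $M=\R^n$. Take independent $f_1,\dots,f_n\in\cR$, and let $\cE$ be spanned by $1$ and the $D^kf_i$. Then $\dim\cE^N\ge cN^{2n}$. We shall apply Lemma \ref{lem:count} with zero weights.

If $\deg P\le1$, give $x_i$ degree two and $\partial_i$ degree one. Then $D$ lowers the degree, which is non-negative on $\fJ(V)$ by Lemma \ref{lem:symb}. So $D$ is nilpotent of index $O(N)$ on $\cE^N$, and its kernel has dimension at least $c'N^{2n-1}$.

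Otherwise, we may take the $\omega_i$ to be positive integer multiples of some $\omega$. By Proposition \ref{prop:flag}, $H$ is diagonalizable on a faithful module, and the differences of its eigenvalues lie in $2\omega\Z$. Hence $\ad H$ is diagonalizable on $\cE$, with eigenvalues in $2\omega\Z$. It has $O(N)$ eigenspaces in $\cE^N$, and one of them has dimension at least $c'N^{2n-1}$. Formal transposition preserves $\cE^N$ and changes the sign of the eigenvalue. Multiplying this eigenspace by the transpose of one of its non-zero elements gives enough constants of motion in $\cE^{2N}$.

Let $M=S^n$. Choose finitely many homogeneous $f_i\in\cR$ of degrees $k_i>0$, among which $n+1$ are independent, with $f_0=r^2$ and $f_1$ not divisible by $r^2$. The operators $(i\ad\widehat H)^lf_i$, $0\le l\le k_i$, span an irreducible $\mathfrak{sl}_2$-module. Up to normalization, their symbols are the coefficients of the binary form $f_i(ax+bp)$ in $(a,b)$.

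Substitute these operators, in symmetrized order, in a multihomogeneous joint $SL_2$-invariant of the forms. The result commutes with $r^2$, $\vartheta$ and $\widehat H$. It is therefore an operator on the sphere that commutes with $H$, and it lies in $\fJ(V)$ by \eqref{cone}. All its monomials have the same order, so its symbol of that order is the invariant evaluated on the forms $f_i(ax+bp)$.

The map from $(x,p)\in\C^{2n+2}$ to these forms is equivariant and generically finite. Generically the forms of $f_0$ and $f_1$ have no common root, so the tuple is stable by the Hilbert--Mumford criterion. Invariants separate stable orbits \cite{GIT}. The symbols obtained thus include $(2n+2)-3=2n-1$ independent functions.
\end{proof}

This completes the proof of Theorem \ref{th:B}.

\subsection{Non-singular potentials}

When there are no real singularities, the locus conditions can be solved completely.

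\begin{prop}\label{prop:smooth}
Let $V$ be a real locus potential that is smooth on all of $\R^n$. Then $V=v_1(x_1)+\dots+v_n(x_n)$ in suitable Cartesian coordinates.
\end{prop}

\begin{proof}
No wall has a real point, since $V$ would be unbounded near it. Each wall therefore has a real normal and a non-real constant term. Both (i) and (ii) imply
\begin{equation}\label{first}
\nabla\alpha\cdot\nabla P=2\sum_{\beta\ne\alpha}m_\beta(m_\beta+1)\frac{\nabla\alpha\cdot\nabla\beta}{\beta^3}\qquad\text{on }\alpha=0.
\end{equation}
Call two walls oblique if they are neither parallel nor orthogonal. By \eqref{first}, the intersection of two oblique walls lies on a third wall.

Suppose that an oblique pair exists. View the walls whose normals lie in the plane of this pair as lines in $\C^2$. Among the intersection points of oblique pairs of these lines, choose one whose imaginary part $\eta$ has maximal length. Three walls pass through it. Their imaginary parts are three real lines through $\eta$ that miss the origin, and so make distinct angles in $(0,\pi)$ with $\eta$. Two of these angles differ by less than $\pi/2$.

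Replace one of the two corresponding walls by its complex conjugate, which gives the parallel line through $-\eta$. The new pair is oblique, and its real lines meet at a point from which the segment $[-\eta,\eta]$ is seen under an acute angle. That point is farther from the origin than $\eta$, which is a contradiction.

The normals are thus pairwise parallel or orthogonal. By \eqref{first} they are eigenvectors of the Hessian of $P$, and the claim follows.
\end{proof}

Each $v_i$ has trivial monodromy. If $V$ is confining, Oblomkov's theorem \cite{Obl} then gives, up to a translation, a dilation and an additive constant,
\begin{equation}
v_i(x)=x^2-2\,\partial_x^2\log\mathrm{Wr}(H_{k_1},\dots,H_{k_l}),
\end{equation}
where the $H_k$ are Hermite polynomials. The smooth confining systems covered by Theorems \ref{th:A} and \ref{th:B} are therefore sums of ordinary and rationally extended oscillators.

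\section{Conclusion}

The mechanism by which $\fJ_2$ solves the generic model on $S^2$ has been shown to operate, on spheres and Euclidean spaces, exactly for the locus potentials. Among real rational systems it is forced by maximal superintegrability. The argument had three steps:
\begin{enumerate}
\item The first order of the high energy expansion makes the potential rational and places its poles on hyperplanes.
\item Scaling limits inherit $2n-1$ constants of motion. This fixes the order of the poles and the growth at infinity, and the absence of a logarithm gives the locus conditions.
\item Conversely, the quasi-invariants and the Hamiltonian generate an algebra that supplies the closure relations, the wavefunctions and the constants of motion.
\end{enumerate}

Several questions are left open. For given multiplicities, the locus conditions are a finite system of algebraic equations, but the full list of their solutions is not known. The conjecture of \cite{TTW} remains open for non-rational potentials. Those of Coulomb or Painlev\'e type have no dynamical algebra of Jacobi type by Theorem \ref{th:A}, so other generators are needed for them. The reality of $V$ was used to exclude isotropic poles and fast growth, and the complex case should have a larger answer. Finally, presentations of the algebras $\fJ(V)$ by generators and relations, like that of $\fJ_2$, have yet to be found.

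\appendix

\section{Two families of Hamiltonians that are not superintegrable}\label{app:A}

\subsection{Homogeneous classical potentials}

Necessary conditions for the superintegrability of homogeneous potentials were obtained in \cite{MPY} from the variational equations. We use a global argument instead.

\begin{lemm}\label{lem:hom}
Let $U$ be a rational function on $\C^n$, $n\ge2$, homogeneous of degree $d$ with $|d|\ge3$. Suppose that $U$ is regular and non-zero at a point $a$ with $a\cdot a=1$, and that $\nabla U(a)$ is parallel to $a$. Then $p^2+U$ does not have $2n-1$ independent rational first integrals.
\end{lemm}

\begin{proof}
Suppose that it does. All non-zero energy levels are equivalent by scaling. On the level $Y=\{p^2+U=1\}$, the Hamiltonian vector field $\xi$ is therefore tangent to the fibres of a rational map $\pi:Y\dashrightarrow Z$ whose generic fibres are irreducible curves.

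The form $\lambda=\frac12\,p\cdot\mathrm dx-\frac1d\,x\cdot\mathrm dp$ satisfies $\lambda(\xi)=1$ and $\iota_\xi\mathrm d\lambda=0$ on $Y$. So $\mathrm d\lambda$ is the pull-back of a rational form $\varpi$ on $Z$. Restrict $\lambda$ to a rational multisection of $\pi$, take the trace to $Z$ and divide by the degree. This gives a rational form $\beta$ with $\mathrm d\beta=\varpi$. Hence $\theta=\lambda-\pi^*\beta$ is closed, and $\theta(\xi)=1$.

The variety $Y$ is rational, since its equation is linear in $p_1+ip_2$. A closed rational form on a rational variety can be written $\theta=\mathrm dR+\sum a_j\,\mathrm dR_j/R_j$, with rational $R,R_j$ and constants $a_j$. Thus
\begin{equation}\label{time}
1=\xi R+\sum_ja_j\,\xi R_j/R_j.
\end{equation}

We now specialize this identity to the solution $x=u(t)a$, for which $\dot u=2\sqrt{1-U(a)u^d}$. Take an algebraic arc in $Y$, with parameter $s$, that starts on this solution at a point where $\dot u\ne0$. Choose it so that for small $s\ne0$ it avoids the zeros and poles of the $R_j$, the poles of $R$, and the locus where $\pi$ is not a submersion. Let $\phi(t,s)$ be the solutions with initial points on the arc. They lie on fibres of $\pi$, so the field $\mathcal F$ generated by $s$ and the components of $\phi$ has transcendence degree at most two. The values at $s=0$ of the elements of $\mathcal F$ that are finite there form a field of transcendence degree at most one. This field contains $u(t)$, so its elements are algebraic functions of $u$.

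Expand $R\circ\phi=\sum_ir_i(t)s^i$ and $R_j\circ\phi=s^{n_j}(q_j(t)+O(s))$, with $q_j\ne0$. By \eqref{time}, the $r_i$ with $i<0$ are constants. Hence $r_0$, like the $q_j$, is the value at $s=0$ of an element of $\mathcal F$. The constant term of \eqref{time} integrates to
\begin{equation}
\int\frac{\mathrm du}{2\sqrt{1-U(a)u^d}}=t=r_0+\sum_ja_j\log q_j+\text{const}.
\end{equation}
By Chebyshev's theorem on binomial differentials \cite{Ritt}, this integral is elementary only if $1/d$ or $1/d-1/2$ is an integer. That is false for $|d|\ge3$.
\end{proof}

\subsection{Quantum potentials with isotropic poles}

\begin{lemm}\label{lem:null}
Let $U(x_1,x_2)$ be real, rational and homogeneous of degree $-2$, with a pole of order $j\ge2$ on $x_1+ix_2=0$. The operators with rational coefficients on $\R^n$ that commute with $-\Delta+U$ have at most $2n-2$ independent principal symbols.
\end{lemm}

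\begin{proof}
Put $x_1\pm ix_2=r\zeta^{\pm1}$ with $\zeta=e^{i\varphi}$, and let $y$ denote the other coordinates. Then $U=u(\zeta)/r^2$, where $u\sim c\,\zeta^{-2b}$ at $\zeta=0$, with $c\ne0$ and $b=j-1\ge1$. Give $\zeta$ weight $1$, give $r,y$ weight $0$, and give $\partial_\varphi,\partial_r,\partial_y$ weight $-b$. The limit is the classical Hamiltonian
\begin{equation}
p_r^2+p_y\cdot p_y+Q/r^2,\qquad Q=p_\varphi^2+c\,\zeta^{-2b},
\end{equation}
for which $Q$ is conserved.

Let $I$ commute with $-\Delta+U$. Its principal symbol $K$ is a Killing tensor, and hence a Laurent polynomial in $\zeta$. Suppose that $K$ has a pole at $\zeta=0$. Then every term of the initial form $F$ of $I$ contains a negative power of $\zeta$. Eliminating $p_\varphi^2$, we get $F=F_0+p_\varphi F_1$. Here $F_0$ and $F_1$ are polynomials in $\zeta^{-1}$ without constant term, with coefficients depending on $r,p_r,y,p_y,Q$.

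On at least one of the two branches $p_\varphi=\pm\sqrt{Q-c\,\zeta^{-2b}}$, the function $F$ therefore has a pole of some order $l\ge1$ at $\zeta=0$. The flow acts as $2ir^{-2}p_\varphi\,\zeta\partial_\zeta$ plus a vector field in the other variables that does not involve $\zeta$. The time derivative of $F$ thus has a pole of order $l+b$. This is impossible, as $F$ is conserved.

So $K$ has no pole at $\zeta=0$. Since $U$ is real, the same argument applies at $\zeta=\infty$, and $K$ does not depend on $\zeta$. All principal symbols then Poisson commute with both $p^2$ and $p_\varphi$.
\end{proof}

\section{Some properties of pseudo-differential operators}\label{app:B}

Write $\partial=\partial_x$. Let $\Psi_1$ be the graded algebra whose component of weight $w\in\Z$ consists of the formal series $\sum_{k\le k_0}a_k(\log x)\,x^{w+k}\partial^k$, where the $a_k$ are polynomials of bounded degree. Let $\Psi$ be its tensor product with the Weyl algebra in $y,\partial_y$, where $\wt y_i=1$ and $\wt\partial_{y_i}=-1$. Differentiation with respect to $\log x$ is a derivation $\tau$ of $\Psi$. Put $h=-\partial^2+c/x^2$ and $H_0=h-\Delta_y$. Let $\cB$ be the subalgebra generated by $h^{\pm1}$, $x^2$, $x\partial$, $y$ and $\partial_y$.

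\begin{lemm}\label{lem:psi}
{\rm(a)} The map $\ad H_0$ sends $\cB$ onto $\cB$.

{\rm(b)} If a power of $\ad H_0$ annihilates $A\in\Psi$, then $\tau A=0$.

{\rm(c)} For odd $j\ge1$ there is $S_j\in\Psi_1$ of weight $j+2$ with $[h,S_j]=x^j$. The square of $\tau S_j$ is a multiple of $h^{-j-2}$. It is non-zero unless $c=m(m+1)$ for an integer $m$ with $0\le m\le(j-1)/2$.
\end{lemm}

\begin{proof}
(a) The derivation $\ad H_0$ is nilpotent on each generator of $\cB$, and $T=\frac12x\partial\,h^{-1}$ satisfies $[H_0,T]=1$. A preimage of $A$ is therefore $\sum_k\frac{(-1)^k}{(k+1)!}T^{k+1}(\ad H_0)^kA$.

(b) Define $G=\sum_{k\ge0}u_kx^{-k}\partial^{-k}$ by $u_0=1$ and $2(k+1)u_{k+1}=(k(k+1)-c)u_k$. Then $G^{-1}hG=-\partial^2$ and $\tau G=0$. Since $\ad\Delta_y$ is locally nilpotent and commutes with $\ad h$, a power of $\ad\partial^2$ annihilates $G^{-1}AG$. On series in which $\partial$ is replaced by a variable $\kappa$, the map $\ad\partial^2$ acts as $(2\kappa+\partial_x)\partial_x$, and the first factor is invertible. The coefficients of $G^{-1}AG$ are thus polynomials in $x$.

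(c) After conjugation by $G$, the equation for $S_j$ is solved by one integration in $x$. The element $\tau S_j$ commutes with $h$ and has weight $j+2$. It is therefore a multiple of $G\partial^{-j-2}G^{-1}$.

Suppose that it vanishes, and let $L=-h$. Then $x^jL^{j/2}=[h,S_jL^{j/2}]$ is a commutator of series without logarithms. The coefficient of $\partial^{-1}$ in a commutator is a total derivative \cite{Adler}, so it has no term in $x^{-1}$.

The coefficient $R_l$ of $\partial^{-1}$ in $L^{l-1/2}$, for $L=\partial^2-v$, obeys the Lenard recursion \cite{Dickey}
\begin{equation}
R_{l+1}'=\tfrac14R_l'''-vR_l'-\tfrac12v'R_l,\qquad R_0=1.
\end{equation}
For $v=c/x^2$, homogeneity gives $R_l=r_lx^{-2l}$, and the recursion becomes
\begin{equation}
(2l+2)\,r_{l+1}=(2l+1)\big(l(l+1)-c\big)\,r_l.
\end{equation}
The coefficient of $x^{-1}\partial^{-1}$ in $x^jL^{j/2}$ is $r_{(j+1)/2}$. It vanishes only for the stated values of $c$.
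\end{proof}

\end{document}
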